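# Exact Euclidean k-means needs $n^{\Omega(kd)}$ time, and has no $n^{O(\sqrt k)}$ algorithm in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1994, Inaba, Katoh and Imai solved $k$-means on $n$ points in $\mathbb R^d$ in time $O(n^{kd+1})$. We prove under the Exponential Time Hypothesis (ETH) that this exponent is optimal up to an absolute constant factor, for every $k\ge2$ and every $d\ge3$. The same lower bound holds for $k$-median. In the plane, we show that $k$-means is W[1]-hard and that the usual square-root phenomenon fails: under ETH, the exponent cannot be $o(k^{\log_3 2})$, where $\log_3 2\approx0.63$.

## 1. Introduction

Fix a rational $z\ge1$. For a set $P$ of $n$ points in $\mathbb R^d$, let
$$\mathrm{OPT}(P)=\min_{c_1,\dots,c_k\in\mathbb R^d}\ \sum_{p\in P}\min_i|p-c_i|^z .$$
The $(k,z)$-clustering problem asks whether $\mathrm{OPT}(P)$ is at most a given threshold. The case $z=2$ is $k$-means and the case $z=1$ is $k$-median. The centers may lie anywhere in $\mathbb R^d$.

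### Previous results

Enumerating Voronoi partitions solves $k$-means in time $O(n^{kd+1})$ [10]. Given a 1-median subroutine, it solves $k$-median in time $n^{O(kd)}$. The $k$-means problem is NP-hard for $k=2$ [1] and for $d=2$ [14]. Fomin, Golovach and Simonov [8] called its fixed-parameter tractability in $k+d$ a long-standing question. In November 2026, Karthik and Minzer [12], following [5], stated the sharper question:

> Is there an exact algorithm for Euclidean $k$-means or $k$-median with running time $n^{o(kd)}$?

The closest results are the following.

* Cohen-Addad, de Mesmay, Rotenberg and Roytman [4] treat the *discrete* problem, where centers come from a given list. Under ETH they exclude time $f(k)n^{o(k)}$ for $d=4$, and for $d=3$ if points may pay penalties. In the plane they give an $n^{O(\sqrt k)}$ algorithm. They note that their lower bounds do not extend to unrestricted centers.
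* Karthik and Minzer [12], repairing [5], exclude the exponents $(k^{1-a}d^{(1+a)/2})^{1-b}$ for $a\in[0,1]$ and $b\in(0,1)$. These are roughly $k\sqrt d$ at one end and $d$ at the other, and they require $d$ to grow with $n$. They use a weaker hypothesis than ETH and also cover $kd$ close to $n$, a range not treated here.
* The related problem of norm maximization over zonotopes is W[1]-hard in the dimension; see [7] and the concurrent work cited there.
* Tan [15] solves $k$-means in time $2^{o(n)}$ in low dimension. Tan also reports that Bai, Fomin and Xu [2] solve planar $k$-means in time $n^{O(k/(\log k)^{2/3})}$. I know [2] only through [15]. Its title announces hardness beyond the plane, so it may overlap with Theorem 1.

### New results

**Theorem 1.** *Assume ETH and fix a rational $z\ge1$. There is $\alpha>0$ such that, for every $k\ge2$ and every $d\ge3$, $(k,z)$-clustering in $\mathbb R^d$ cannot be solved in time $O(n^{\alpha kd})$. This holds for distinct, unweighted points with integer coordinates bounded by $n^{O(1)}$.*

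In particular, there is no $f(k,d)\,n^{o(kd)}$ algorithm for any function $f$. This answers the question above for both objectives. The proof also excludes $(1+\varepsilon)$-approximation in time $f(k,d)(n/\varepsilon)^{o(kd)}$, and it extends the lower bound of [4] to $d=3$ without penalties.

**Theorem 2.** *Consider $k$-means on distinct, unweighted points of $\mathbb Z^2$.*

*(a) With coordinates bounded by $n^{O(1)}$, the problem is W[1]-hard in $k$. Under ETH it has no $f(k)\,n^{o(\sqrt k)}$ algorithm for any computable $f$.*

*(b) With coordinates written in binary, under ETH it has no $f(k)\,L^{o(k^{\log_32})}$ algorithm for any $f$, where $L$ is the input length.*

Part (a) is tight. With bounded coordinates there are only $n^{O(1)}$ possible centroids, so the planar algorithm of [4] applies. Part (b) shows that, in general, planar $k$-means is strictly harder than its discrete version.

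### The idea and its sources

The starting point is the reduction of Chitnis and Saurabh [3] for discrete $k$-center. They force one center to lie near each of $k$ sites. The tiny displacement of a center stores a $d$-tuple of values. A row of closely spaced points halfway between two sites then compares their displacements.

We carry this idea over to sum objectives with free centers. Pinning a center now costs a convex quadratic in its displacement. A row of points across a bisector contributes an arbitrary concave piecewise linear function of one linear form. We make the two contributions cancel at integer points, so that only the number of violated constraints remains.

Neighborly Voronoi diagrams were used for clustering lower bounds in [4]; we use the classical example of two skew lines. In the plane we combine Koebe's circle packing theorem [13] with Karatsuba's multiplication [11]. We also pack bits by Chinese remaindering, as in Williams [17].

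### Conventions

A *formula of size $N$* is a CNF formula with $N$ literal occurrences, one to three in each clause and one to three of each variable. By sparsification [9] and the standard reduction of occurrences [16], ETH gives $\delta_0>0$ such that satisfiability of these formulas cannot be decided in time $O(2^{\delta_0N})$.

We write $t_+=\max(t,0)$. The unit vectors are $e_r$, and $\mathbf 1$ is the all-ones vector.

## 2. Dimension three and above

### 2.1 Clustering simulates hinge systems

Fix *anchors* $a_1,\dots,a_k\in\mathbb R^d$ at pairwise distance at least 1. A point $q$ is a *witness* for the ordered pair $(i,j)$, where $i\ne j$, if
$$|q-a_i|=|q-a_j|\qquad\text{and}\qquad|q-a_l|^2\ge|q-a_i|^2+1\quad\text{for all }l\ne i,j.$$
Its *form* is the following linear function of $u=(u_1,\dots,u_k)\in(\mathbb R^d)^k$:
$$\ell_q(u)=\langle q-a_i,u_i\rangle-\langle q-a_j,u_j\rangle .$$

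A *hinge system* consists of anchors and a function
$$\Phi(u)=\sum_i\mu_i|u_i|^2+A(u)-\sum_{(q,\theta,w)}w\,(\ell_q(u)-\theta)_+ .$$
Here $\mu_i\ge1$ and $A$ is affine. Each *hinge* $(q,\theta,w)$ has a witness $q$, a threshold $\theta$ and a weight $w\ge0$. The system has *size* $K\ge2$ if its data are rational, have absolute value at most $K$, and take at most $K$ bits in total.

**Lemma 3.** *From a hinge system of size $K$ one can compute, in time $K^{O(1)}$, a set $P\subset\mathbb Z^d$ and an integer $T$ such that*
$$\min\Phi\le0\ \Rightarrow\ \mathrm{OPT}(P)\le T,\qquad\quad \min\Phi\ge1/K\ \Rightarrow\ \mathrm{OPT}(P)\ge T+1 .$$
*We have $K\le|P|\le K^{O(1)}$, and $T$ and all coordinates are bounded by $K^{O(1)}$. The exponents depend only on $z$.*

*Proof.* Let $\varepsilon=K^{-c}$ for a large constant $c$. We write "poly" for a bound $K^{O(1)}$ whose exponent does not depend on $c$. We first build an instance with real weights. Put
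$$\rho=\frac1{16\sum_i\mu_i},\qquad\kappa=z(d+z-2)\ge d/2 .$$

* For each anchor, place $2d$ *pins* at $a_i+\varepsilon b_i\pm\rho e_r$, for $1\le r\le d$. Each has weight $\mu_i\rho^{2-z}/(\kappa\varepsilon^2)$.
* For each hinge $(q,\theta,w)$ with pair $(i,j)$, place a *test point* at $q+\varepsilon\theta(a_j-a_i)/|a_j-a_i|^2$. Its weight is $w/(\varepsilon zR^{z-2})$, where $R=|q-a_i|\ge\frac12$.

The vectors $b_i$ are determined by requiring that
$$-2\sum_i\mu_i\langle b_i,u_i\rangle-\sum_{(q,\theta,w)}w\langle q-a_j,u_j\rangle\quad\text{is the linear part of }A.\tag{1}$$
Thus $|b_i|\le\mathrm{poly}$.

*Step 1: there is one center near each anchor.* Take $c_i=a_i+\varepsilon b_i$ as a reference solution. It pays $C_0=2d\rho^2\sum_i\mu_i/(\kappa\varepsilon^2)$ for the pins and at most $\mathrm{poly}/\varepsilon<C_0$ for the test points.

Suppose a solution has no center within $1/4$ of some $a_i$. The pins of $a_i$ are then at distance at least $1/8$ from all centers. They cost at least $2d\rho^2(8\rho)^{-z}/(\kappa\varepsilon^2)\ge2C_0$, which is more than the reference solution. So an optimal solution has exactly one center $c_i=a_i+\varepsilon u_i$ within $1/4$ of each $a_i$. That center serves the pins of $a_i$.

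*Step 2: the displacement $u$ is bounded.* Let $\varphi(x)=\sum_{r,\pm}|x\pm e_r|^z$. Taylor expansion gives
$$\varphi(x)=2d+\kappa|x|^2+O(d|x|^3)\qquad(|x|\le\tfrac12).\tag{2}$$
Since $\varphi$ is convex, there is a constant $r_0>0$ such that $\varphi(x)-2d\ge\frac\kappa2\min(|x|,r_0)^2$ for all $x$.

The pins of $a_i$ cost $\mu_i\rho^2\varphi(x_i)/(\kappa\varepsilon^2)$, where $x_i=\varepsilon(u_i-b_i)/\rho$. In an optimal solution, the excess of the total pin cost over $C_0$ is at most the saving on test points relative to the reference solution.

This saving is at most $\mathrm{poly}/\varepsilon$, which forces $|x_i|<r_0$ for all $i$. Hence the excess is at least $\frac12|u-b|^2$. The test cost is $(\mathrm{poly}/\varepsilon)$-Lipschitz in these centers, so the saving is also at most $\mathrm{poly}\cdot|u-b|$. It follows that $|u|\le\mathrm{poly}$.

The minimizers of $\Phi$ satisfy such a bound too, because $\Phi(u)-\Phi(0)\ge|u|^2-\mathrm{poly}\cdot|u|$.

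*Step 3: the cost is $\Phi$ plus a constant.* Let $|u|\le\mathrm{poly}$. The following expressions hold up to an error $\varepsilon\cdot\mathrm{poly}$. By (2), the pins cost $C_0+\sum_i\mu_i|u_i-b_i|^2$. By the witness property, a test point is served by $c_i$ or $c_j$. Its weighted costs at these two centers are
$$\frac{wR^2}{z\varepsilon}+\frac{w\theta}2-w\langle q-a_i,u_i\rangle\qquad\text{and}\qquad\frac{wR^2}{z\varepsilon}-\frac{w\theta}2-w\langle q-a_j,u_j\rangle .$$
Their minimum is the second expression minus $w(\ell_q(u)-\theta)_+$. By (1), the total cost is $C+\Phi(u)$ for an explicit constant $C$. So the weighted optimum is within $1/(10K)$ of $C+\min\Phi$.

*Step 4: removing the weights.* Let $Q$ be a sufficiently large constant power of $K$, chosen after $\varepsilon$. Replace each point of weight $\omega$ by $Q\omega\pm1$ unweighted copies. Move the copies by at most $1/Q$ to distinct points of $Q^{-3}\mathbb Z^d$.

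Optimal centers can be taken in the convex hull of the input. So, after division by $Q$, these two operations change the optimum by at most $K^{O(1)}/Q\le1/(10K)$. Finally, scale by $Q^3$ and let $T$ be an integer within 1 of $Q^{1+3z}(C+\frac1{2K})$. All real numbers used can be approximated to the required accuracy in time $K^{O(1)}$. ∎

### 2.2 A layout with $\Omega(kd)$ usable coordinates

We designate some of the $kd$ scalar coordinates of $u$ as *slots*. Let $V$ be the subspace on which all other coordinates vanish. An anchor with no slot is a *guard*, and $u^\circ$ denotes the part of $u$ that belongs to guards. A *scaled form* is a positive multiple of the form of a witness.

**Lemma 4.** *Let $k\ge2$, $d\ge3$ and $B\ge2$ be integers. There are $k$ anchors in $\mathbb R^d$, with $s$ left slots and $s$ right slots for some $s\ge kd/28$, such that:*

*(a) For every slot $v$ there is a scaled form $\ell_v(u)=u_v+(\text{a linear function of }u^\circ)$.*

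*(b) For every left slot $x$ and right slot $y$ there are scaled forms $\ell^+_{xy},\ell^-_{xy}$ with $\ell^\pm_{xy}(u)=Bu_y\pm u_x$ for all $u\in V$.*

*All numerators and denominators involved are bounded by $(kdB)^{O(1)}$.*

*Proof.* **Case $k\le3$.** Take $a_i=2(i-1)\mathbf 1$. Use $2\lfloor d/2\rfloor$ coordinates of $u_1$ as slots, half left and half right. Every $q$ with $\langle q,\mathbf 1\rangle=d$ is a witness for $(1,2)$. For (a), take $q=de_v$. For (b), take $q=d(Be_y\pm e_x)/(B\pm1)$.

**Case $k\ge4$.** Put $m=\lfloor(d-1)/2\rfloor\ge d/4$ and $t=\lfloor k/4\rfloor\ge k/7$. Work in $\mathbb R^m\times\mathbb R^m\times\mathbb R\subseteq\mathbb R^d$, and let $\sigma_i=2i\mathbf 1\in\mathbb R^m$. The anchors are
$$\text{left: }(\sigma_i,0,0),\quad0\le i<\lceil k/2\rceil,\qquad\qquad\text{right: }(0,\sigma_j,m+1),\quad0\le j<\lfloor k/2\rfloor .$$
The left slots are the first-factor coordinates of the left anchors with indices $0,2,\dots,2t-2$. The right slots are the second-factor coordinates of the right anchors with those indices. So $s=tm$.

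For (a), consider coordinate $r$ of left anchor $i$, and take $q=(\sigma_i+me_r,0,0)$. Its squared distance to left anchor $i+l$ is $m^2+4ml(l-1)$. Its squared distance to every right anchor is at least $(m+1)^2$. So $q$ is a witness for anchor $i$ and the guard $i+1$, and $\ell_q/m$ is as required. Right slots are symmetric.

For (b), let $x$ be coordinate $r$ of left anchor $i$, and let $y$ be coordinate $r'$ of right anchor $j$. Take
$$q=(\sigma_i+p,\ \sigma_j+p',\ h),\qquad p=\pm\frac{e_r}{2B},\qquad p'=-\frac{e_{r'}}2 .$$
Choose $h$ so that $q$ is equidistant from the two anchors. This is a linear equation in which $h$ has coefficient $2(m+1)$.

Replacing $i$ by $i+l$ with $l\ne0$ increases the squared distance by $4l^2m-4l\langle p,\mathbf 1\rangle\ge2$. The same holds for $j$, so $q$ is a witness. On $V$ its form is $(Bu_y\pm u_x)/(2B)$. ∎

### 2.3 Encoding a formula

**Proposition 5.** *Given $k\ge2$, $d\ge3$ and a formula of size $N$, one can compute a hinge system of size $K=(kd\,2^{N/(kd)})^{O(1)}$ in time $K^{O(1)}$. If the formula is satisfiable, then $\min\Phi\le0$. Otherwise $\min\Phi\ge1/K$.*

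*Proof.* Apply Lemma 4 with $B=3^b$, where $b=\lceil N/s\rceil$. Let $\mathcal G\subset V$ be the set of points whose slots all have values in $\{0,\dots,B-1\}$.

*Constraints.* Pad each clause to three literals by repetition. Assign at most $b$ clauses to each left slot; its ternary digits select one literal in each of them. Assign at most $b$ variables to each right slot; a digit 0 means false and any other digit means true.

For each clause and each of its three literals, impose the constraint "if this literal is selected, it is true". Such a constraint $e$ involves one left slot $x$ and one right slot $y$. For $g\in\mathcal G$, let $\chi_e(g_x,g_y)\in\{0,1\}$ indicate that $e$ is violated, and let $\mathrm{viol}(g)=\sum_e\chi_e(g_x,g_y)$. The formula is satisfiable exactly when $\mathrm{viol}$ vanishes somewhere on $\mathcal G$.

*Constraints as concave functions.* Define $\psi_e$ on the integers $0,\dots,B^2-1$ by
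$$\psi_e(Bj+i)=\chi_e(i,j)-(Bj+i)^2\qquad(0\le i,j<B).$$
Define $\psi(i)=-i^2$ on the integers $-B,\dots,B^2$. Interpolate both functions linearly, and extend their end pieces to all of $\mathbb R$.

The second differences of both functions are at most $2-2=0$, so both are concave. Each is therefore an affine function minus a nonnegative combination of $O(B^2)$ terms $(\,\cdot-\theta)_+$. Put
$$G(u)=\sum_e\Big(\psi_e(\ell^+_{xy}(u))+\psi(\ell^-_{xy}(u))\Big).$$
The cross terms cancel, since $(Bj+i)^2+(Bj-i)^2=2B^2j^2+2i^2$. Hence there are explicit integers $\lambda_v\ge0$ such that
$$G(g)=\mathrm{viol}(g)-\sum_v\lambda_vg_v^2\qquad(g\in\mathcal G).\tag{3}$$

*Attracting $u$ to the grid.* For $\gamma>0$ and real $\xi$,
$$\xi^2-2\sum_{j=0}^{B-2}\big(\xi-\gamma(j+\tfrac12)\big)_+=\min_{i\in\{0,\dots,B-1\}}\big((\xi-i)^2+(\gamma-1)i^2\big).\tag{4}$$
Indeed, the positive terms form a prefix of the sum, and $2\sum_{j<i}(\xi-\gamma(j+\frac12))=2i\xi-\gamma i^2$. For a small $\eta>0$, define
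$$\Phi(u)=|u|^2+\eta^{-2}|u^\circ|^2-2\sum_v\sum_{j=0}^{B-2}\Big(\ell_v(u)-(1+\eta\lambda_v)(j+\tfrac12)\Big)_++\eta\,G(u).$$
This is a hinge system.

*The gap.* Since $N\le kdB$, there is an integer $\Lambda=(kdB)^{O(1)}$, independent of $\eta$, with two properties. First, $G$ is $\Lambda$-Lipschitz. Second, replacing every $\ell_v(u)$ by $u_v$ changes $\Phi(u)$ by at most $\Lambda|u^\circ|$.

By (3) and (4), $\Phi(g)\le\eta\,\mathrm{viol}(g)$ for $g\in\mathcal G$. For arbitrary $u$, the same identities give
$$\begin{aligned}\Phi(u)&\ge\min_{g\in\mathcal G}\Big(|u-g|^2+\eta\sum_v\lambda_vg_v^2\Big)+\eta G(u)+\eta^{-2}|u^\circ|^2-\Lambda|u^\circ|\\&\ge\min_{g\in\mathcal G}\Big(\eta\,\mathrm{viol}(g)+|u-g|^2-\eta\Lambda|u-g|\Big)-\frac{\eta^2\Lambda^2}4\\&\ge\eta\min_{g\in\mathcal G}\mathrm{viol}(g)-\frac{\eta^2\Lambda^2}2 .\end{aligned}$$
Take $\eta=\Lambda^{-2}$. Then $\min\Phi\le0$ for satisfiable formulas, and $\min\Phi\ge\eta/2$ otherwise. Both the size of the system and $2/\eta$ are $(kdB)^{O(1)}$, and $B\le3^{1+28N/(kd)}$. ∎

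**Proof of Theorem 1.** Proposition 5 and Lemma 3 reduce a formula of size $N$ to a clustering instance. The reduction time, the number $n$ of points and the threshold $T$ are all at most $(kd\,2^{N/(kd)})^{C}$, where $C$ depends only on $z$.

Put $\alpha=\delta_0/C$, and suppose that some fixed $k,d$ admit an $O(n^{\alpha kd})$ algorithm. It must read its input, so $\alpha kd\ge1$. We can then decide satisfiability in time $O(2^{CN/(kd)}+2^{C\alpha N})=O(2^{\delta_0N})$, a contradiction. ∎

The two consequences stated after Theorem 1 follow from the gap in Lemma 3. A $(1+\frac1{2T})$-approximation distinguishes the two cases. For $d=3$, restricting the centers to a sufficiently fine grid of $K^{O(1)}$ candidates changes the optimum by less than $1/2$.

## 3. The plane

In this section $z=2$. We use an intermediate problem.

A *hub instance* has a connected planar bipartite graph $H$, whose two vertex classes are called *variables* and *hubs*. Each variable $x$ has a finite nonempty domain. Each value $s$ in that domain has a cost $c_x(s)\in\mathbb Z$ and exerts a force $F_{xh}(s)\in\mathbb Z^2$ on each adjacent hub $h$. The question is whether some assignment $(s_x)$ has energy
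$$E=\sum_xc_x(s_x)-\sum_h\Big|\sum_{x\sim h}F_{xh}(s_x)\Big|^2\le0 .$$

### 3.1 Planar k-means simulates hub instances

**Lemma 6.** *Consider a hub instance with $m\ge1$ edges, explicitly listed domains of size at most $B$, and numbers of absolute value at most $U$, where $B,U\ge2$. It reduces to an equivalent planar $k$-means instance with $k=\Theta(m)$. This instance has $n$ distinct integer points, where $B\le n\le f(m)B^{O(1)}$, and coordinates bounded by $(nU)^{O(1)}$. The reduction takes time $f(m)(B\log U)^{O(1)}$. Here $f$ is computable.*

It is essential that $n$ does not depend on $U$. The forces must therefore be simulated exactly, rather than through large multiplicities.

*Proof.* By repeating values, assume that every domain is $\{0,\dots,B\}$. Subtract $F_{xh}(0)$ from each force, move the resulting linear terms into the costs, and subtract constants. We may then assume $F_{xh}(0)=0$ and $c_x(0)=0$, and ask whether $\min E\le E_0$ for an integer $E_0$. The bound $U$ grows to at most $(mU)^{O(1)}$.

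**Step 1: sites and links.** We construct *sites* $a_1,\dots,a_k$ and *links* between them. In this proof, a witness for two sites is the center of a closed disk that has both on its boundary and contains no other site.

A link $g$ has a *donor* site, a *receiver* site, a witness $q_g$ for them, and a positive integer mass $\phi_g$. Let $\sigma_{gi}$ be $1$ if $i$ is the receiver, $-1$ if $i$ is the donor, and $0$ otherwise. Put
$$v_{gi}=\sigma_{gi}\phi_g(q_g-a_i).$$

By Koebe's theorem [13], $H$ is the tangency graph of a family of disks with disjoint interiors. We take the following sites.

* The center of each disk. We write $a_x$ and $a_h$ for these.
* For each variable $x$, a *guard* of $a_x$ on the boundary of its disk. It is not a tangency point, and its radius is not perpendicular to the radius through any tangency point of that disk.
* For each edge $xh$, eight points on the common tangent line, very close to the tangency point $o$. In order along the line they form four pairs, each consisting of a *port* and its *guard*.

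Thus $k=\Theta(m)$. Call the ports and the variable centers *active*. Each active site receives a *guard link* from its guard. Each port of the edge $xh$ also has one link to $a_x$ and one to $a_h$. We arrange two properties.

> **(G1)** If $i$ is active with guard link $g^*$, then $\langle v_{g^*i},v_{gi}\rangle>0$ for every other link $g$ at $i$.
>
> **(G2)** For each edge $xh$, its four links at $a_h$ satisfy $\sum_g\sigma_{gh}\phi_g=0$ and $\sum_gv_{gh}=0$. Their bisectors are pairwise nonparallel.

For a guard link, take the midpoint as the witness. This is clearly valid for a port. It is valid for $a_x$ because a disk whose diameter is a radius of a packing disk lies inside that disk and meets its boundary only once.

Now let $p$ be a port of $xh$, and let $a$ be $a_x$ or $a_h$. Consider the disk through $a$ that touches the common tangent line at $p$. It avoids the other seven sites on that line. As these sites approach $o$, it converges to the disk with diameter $ao$, so it avoids all remaining sites too. Its center $q$ is therefore a witness.

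The vector $q-p$ is perpendicular to the tangent line, but the bisector of $p$ and $a$ is not. So an arbitrarily small shift of $q$ along the bisector ensures (G1) at $p$, *whichever direction the link has*.

For a link at $a_x$, the vector $q-a_x$ is close to $(o-a_x)/2$, so it is not perpendicular to the guard's radius. Direct the link so that (G1) holds at $a_x$. Then shift its witness so that (G1) holds at the port. Give the link mass 1.

The four unshifted witnesses at $a_h$ lie on the parabola with focus $a_h$ whose directrix is the tangent line. They therefore have an affine dependence, unique up to scaling, with four nonzero coefficients. Choose the $\sigma_{gh}$ to be the signs of these coefficients. Then shift the witnesses so that (G1) holds at the ports. Small shifts preserve the signs of the dependence. The bisectors are nonparallel because the ports lie on a line that misses $a_h$.

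All strict conditions survive a small perturbation that keeps each witness on its bisector. So we may take all sites and witnesses to be rational. Scale each affine dependence to integers, and use the absolute values of its coefficients as masses. This gives (G2).

Such a rational configuration can be found by exhaustive search, in time depending only on $H$. All guard links receive the same mass $M$, chosen next.

**Step 2: synchronization.** The *gadget* of $x$ consists of $a_x$, the ports of the edges at $x$, the guards of these sites, and all their links. Call a vector $t=(t_g)$ *synchronized* if it is constant on the links of each gadget. Define
$$\kappa_g=\sum_{i\text{ not a hub}}\Big\langle v_{gi},\sum_{g'}v_{g'i}\Big\rangle,\qquad Q(t)=\sum_g\kappa_gt_g^2-\sum_i\Big|\sum_gt_gv_{gi}\Big|^2 .$$
Expanding gives
$$Q(t)=\sum_{i\text{ not a hub}}\ \sum_{\{g,g'\}}\langle v_{gi},v_{g'i}\rangle(t_g-t_{g'})^2-\sum_h\Big|\sum_gt_gv_{gh}\Big|^2 .$$

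No site has two guard links. So $Q=MQ_1+Q_0$, where $Q_0$ and $Q_1$ do not depend on $M$, and $MQ_1$ collects the pairs that contain a guard link. By (G2), both forms are invariant under adding a synchronized vector. By (G1), $Q_1$ is positive semidefinite and vanishes only on synchronized vectors. Also by (G1), every $\kappa_g$ tends to infinity with $M$.

We can therefore compute $M$ from $H$ so that all $\kappa_g\ge1$ and
$$Q(t)\ge1\quad\text{for every unsynchronized integer vector }t.\tag{5}$$
On synchronized vectors, $Q=0$.

**Step 3: the points.** From now on, $O^*$ hides a factor $f(m)B^{O(1)}$ that is independent of $U$ and $W$. Here $W=f(m)B^{O(1)}$ is an integer chosen large enough to dominate all these factors. Put $\delta=1/(WU)$.

For each link $g$ and each $r=1,\dots,B$, place a *batch* of $\phi_g$ copies of the point $p_{gr}=q_g+\xi_{gr}/W$. If $g$ has donor $i$ and receiver $j$, the *price* of this batch is
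$$\pi_{gr}=W\phi_g\big(|p_{gr}-a_j|^2-|p_{gr}-a_i|^2\big)=2\phi_g\langle\xi_{gr},a_i-a_j\rangle .$$
Choose the component of $\xi_{gr}$ normal to the bisector so that $\pi_{gr}=\kappa_g(2r-1)$. On the guard link of each $a_x$, add a correction $y_{xr}$ to this price. The corrections satisfy $|y_{xr}|\le y_0:=1/(8kB)$ and are fixed in Step 5.

Components along the bisector do not affect prices. For each edge $xh$, choose these components on two of its four links at $a_h$ so that, summing over those four links,
$$\sum_g\sigma_{gh}\phi_g\,\xi_{gr}=W\delta\,\big(F_{xh}(r)-F_{xh}(r-1)\big).\tag{6}$$
This is possible because the bisectors are nonparallel. Set all other such components to zero. Then $|\xi_{gr}|=O^*(1)$.

The *initial cluster* of site $i$ contains all batches with donor $i$. Add copies of one further point $\tilde a_i$ so that this cluster has exactly $W$ points and centroid exactly $a_i$. Then $|\tilde a_i-a_i|=O^*(1/W)$, and $n=kW$.

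**Step 4: optimal partitions.** The initial partition has cost $C_0=O^*(1)$. So an optimal solution has a center within $O^*(W^{-1/2})$ of each $\tilde a_i$, and this accounts for all $k$ centers. Each batch is closest to the center of its donor or of its receiver.

Hence some optimal partition arises from the initial one by moving, for each link $g$, a set $T_g\subseteq\{1,\dots,B\}$ of batches to the receiver. For any such choice $T=(T_g)$, put
$$t_g=|T_g|,\qquad w_i=\sum_g\sigma_{gi}\phi_gt_g,\qquad S_i=\sum_g\sum_{r\in T_g}\sigma_{gi}\phi_g(p_{gr}-a_i).$$
For any point $a$, a cluster $X$ has cost $\sum_{p\in X}|p-a|^2-|\sum_{p\in X}(p-a)|^2/|X|$. This gives the exact formula
$$\Delta(T):=W\big(\mathrm{cost}(T)-C_0\big)=\sum_g\sum_{r\in T_g}\pi_{gr}-\sum_i\frac W{W+w_i}|S_i|^2 .\tag{7}$$
We have $w_i=O^*(1)$ and $S_i=\sum_gt_gv_{gi}+O^*(1/W)$. Therefore
$$\Delta(T)\ge Q(t)+\sum_g\kappa_g\Big(\sum_{r\in T_g}(2r-1)-t_g^2\Big)-\frac18-O^*(1/W).$$

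The expression in parentheses is zero if $T_g=\{1,\dots,t_g\}$, and at least 2 otherwise. By (5), it follows that $\Delta(T)>0$ unless there is an assignment $(s_x)$ with $T_g=\{1,\dots,s_x\}$ for all links $g$ in the gadget of $x$. The initial partition has $\Delta=0$. So the optimum is attained at a partition that comes from an assignment.

**Step 5: tuning the costs.** For such a partition, (G2) and (6) give exactly $w_h=0$ and $S_h=\delta\sum_{x\sim h}F_{xh}(s_x)$. Every other term of (7) belongs to a single gadget. Thus
$$\Delta=\sum_x\Delta_x(s_x)-\delta^2\sum_h\Big|\sum_{x\sim h}F_{xh}(s_x)\Big|^2 .$$
Here $\Delta_x(0)=0$, and $\Delta_x(r)$ depends on the corrections only through $y_{x1},\dots,y_{xr}$. By the definition of $\kappa_g$, its terms of order $r^2$ cancel, leaving
$$\Delta_x(r)=y_{x1}+\dots+y_{xr}+O^*(1/W).$$

Choose the corrections successively so that $|\Delta_x(r)-\delta^2c_x(r)|\le\delta^2/(8k)$. To see that this is possible, suppose it holds for $r-1$. Then $\Delta_x(r-1)=O(1/W)$, so
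$$\Delta_x(r)-\delta^2c_x(r)=y_{xr}+O^*(1/W).$$
As a function of $y_{xr}$, the left side changes sign on $[-y_0,y_0]$. By (7), it is a quadratic polynomial with derivative $O^*(1)$ on that interval. So $O(\log(WU))$ bisection steps find a suitable value.

We conclude that $\mathrm{OPT}$ is within $\delta^2/(8W)$ of $C_0+(\delta^2/W)\min E$. Since $E$ is an integer, the threshold $C_0+(\delta^2/W)(E_0+\frac12)$ separates the two cases, with a margin of $(nU)^{-O(1)}$. Finally, move the points to distinct nearby points of a sufficiently fine grid, of spacing $(nU)^{-O(1)}$, and scale to integers. ∎

**Proof of Theorem 2(a).** In Grid Tiling, each cell of an $\ell\times\ell$ grid chooses a pair from a given subset of $\{1,\dots,n_0\}^2$. Vertical neighbors must agree in the first entry, and horizontal neighbors in the second. The problem is W[1]-hard in $\ell$, and under ETH it has no $f(\ell)n_0^{o(\ell)}$ algorithm [6, Chapter 14].

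Use one variable for each cell and one hub for each pair of neighbors. The identity
$$(a-b)^2=2a^2+2b^2-|(a+b,0)|^2\tag{8}$$
expresses the total squared disagreement as the energy of a hub instance. Apply Lemma 6 with $m=\Theta(\ell^2)$, $B=n_0^2$ and $U=O(n_0^2)$. ∎

### 3.2 One multiplication encodes a formula

Fix a base $\beta$. A *digit set of length $D$* is a set
$$\Big\{\sum_{i<D}y_i\beta^i:\ y_i\in A_i\Big\},$$
given by nonempty lists $A_i$ of nonnegative integers. Its *height* is the largest listed integer. The height may exceed $\beta$.

**Lemma 7.** *Fix $D$. Given a formula of size $N\ge5D^4$, one can compute in time $O_D(2^{O(N/D)})$:*

* *a base $\beta=O_D(2^{O(N/D)})$;*
* *a positive integer $\lambda<\beta^{2D}$;*
* *digit sets $\mathcal X,\mathcal X'$ of length $4D$ and height less than $\beta$.*

*The formula is satisfiable if and only if $X'=\lambda X$ for some $X\in\mathcal X$ and $X'\in\mathcal X'$. The constants in the exponents are absolute.*

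*Proof.* Split the variables into blocks $i=0,\dots,D-1$ and the clauses into blocks $j=D,\dots,2D-1$. Let $N_{ij}$ count the occurrences of variables of block $i$ in clauses of block $j$.

Each occurrence shares a variable or a clause with at most five occurrences, including itself. So under independent uniform choices of blocks, $\sum_{i,j}(N_{ij}-N/D^2)^2$ has expectation at most $5N$. The method of conditional expectations finds a split with
$$N_{ij}\le N/D^2+\sqrt{5N}\le b:=\lceil2N/D^2\rceil\qquad\text{for all }i,j.$$

For $1\le r<2D$, let $p_r=1+r\,(2D)!\,2^b$. These numbers are pairwise coprime and exceed $2^b$. Let $\Pi$ be their product. Let $\iota_r\in[0,\Pi)$ be congruent to 1 modulo $p_r$ and to 0 modulo the others. Put
$$\beta=D\Pi^2,\qquad\lambda=\sum_{r=1}^{2D-1}\iota_r\beta^r .$$

*The set $\mathcal X$.* Block $i$ has at most $2^{Db}$ truth assignments. For each of them, put one number $y_i\in[0,\Pi)$ in the list for digit $i$. For every clause block $j$, its residue modulo $p_{j-i}$ encodes in binary the truth values of the $N_{ij}$ corresponding literal occurrences. Its other residues are zero. The lists for digits $i\ge D$ are $\{0\}$.

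*The set $\mathcal X'$.* For a clause block $j$, the list for digit $j$ contains those $y'\in[0,\beta)$ whose residues modulo $p_{j-i}$, for $0\le i<D$, encode literal values that satisfy every clause of the block. All other digits range over $[0,\beta)$.

Let $X=\sum_iy_i\beta^i\in\mathcal X$. The coefficient of $\beta^j$ in the product $\lambda X$ is $\sum_{i<D}\iota_{j-i}y_i$, where undefined $\iota_r$ are zero. This is less than $\beta$, so there are no carries. For a clause block $j$, this digit is congruent to $y_i$ modulo $p_{j-i}$ for every $i<D$. Hence $\lambda X\in\mathcal X'$ exactly when the assignment encoded by $X$ satisfies all clauses. ∎

### 3.3 Karatsuba's recursion is planar

Call a variable $Y$ of a hub instance *quadratic* if it satisfies four conditions:

* its domain is a digit set;
* its cost is an integer multiple of $Y^2$;
* each of its forces is $Y$ times a fixed integer vector;
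* it has at most three adjacent hubs.

**Lemma 8.** *Suppose all variables of a hub instance are quadratic, with domains of length $2\ell$ and height at most $J$. There is an instance with the same minimum energy and three times as many variables, all quadratic, with domains of length $\ell$ and height at most $2J$. Its graph depends only on the old graph. A common bound on the bit lengths of $\beta^{2\ell}$, the domain values and the coefficients grows by at most a constant factor.*

*Proof.* Put $\Gamma=\beta^\ell$. Replace each variable $Y$, with lists $A_i$, by variables $Y_1,Y_2,Y_3$. For $i<\ell$, their lists are $A_i$, $A_{\ell+i}$ and the sumset $A_i+A_{\ell+i}$, respectively.

Call their values *consistent* if $Y_3=Y_1+Y_2$. Over consistent values, $Y=Y_1+\Gamma Y_2$ ranges over exactly the old domain, and
$$Y=Y_1+\Gamma Y_2=(\Gamma-1)Y_2+Y_3=\Gamma Y_3+(1-\Gamma)Y_1,\tag{9}$$
$$Y^2=(1-\Gamma)Y_1^2+(\Gamma^2-\Gamma)Y_2^2+\Gamma Y_3^2 .\tag{10}$$

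Use (10) to distribute the cost of $Y$ among the new variables. For its at most three hubs $h_1,h_2,h_3$, distribute the forces using the first, second and third expressions in (9), respectively. Let $E'$ be the energy after doing this for all variables. On consistent assignments, $E'$ equals the old energy.

To enforce consistency, we use the identity
$$4(Y_1+Y_2-Y_3)^2=36Y_1^2+9Y_2^2+9Y_3^2-\big|(4,4)Y_1+(1,-2)Y_2+(2,-1)Y_3\big|^2 .$$
Take an integer $R>\max|E'|$, obtained by bounding $E'$ term by term. For each triple, add $R^2$ times this expression to the energy. This adds quadratic costs and one new hub adjacent to $Y_1,Y_2,Y_3$. Every inconsistent assignment now has energy greater than $4R^2-R>R$. So the minimum is unchanged.

For planarity, draw the hexagon $h_1Y_2h_2Y_3h_3Y_1$ in a thin neighborhood of the old edges at $Y$, omitting any absent hubs. Put the new hub inside it. Each new variable has degree at most three.

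Every new coefficient is bounded by a fixed polynomial in the old numbers, $\Gamma$ and the number of variables. Taking the common bit-length bound to cover the number of variables as well gives the last claim. ∎

**Proof of Theorem 2(b).** Fix a power of two $D$, and apply Lemma 7 to a formula of size $N\ge 5D^4$. By (8), $(X'-\lambda X)^2$ is the energy of an instance with two quadratic variables and one hub. Its minimum is at most zero exactly when the formula is satisfiable.

Apply Lemma 8 a total of $\log_2(4D)$ times. The result has $18D^{\log_23}$ variables, each of degree at most three. Every domain now has length one, so it is an explicit subset of $\{0,\dots,4D\beta\}$. All numbers have $D^{O(1)}\log\beta$ bits.

Lemma 6 then gives an equivalent planar $k$-means instance with
$$k=\Theta(D^{\log_23}),\qquad L=O_D(2^{CN/D}),$$
where $C$ is an absolute constant and $k$ depends only on $D$. The construction time obeys the same bound as $L$.

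Suppose an algorithm runs in time $f(k)L^{g(k)}$ with $g(k)=o(k^{\log_32})$. Then $g(k)=o(D)$, so we can fix $D$ with $C(1+g(k))/D\le\delta_0$. This decides satisfiability in time $O(2^{\delta_0N})$, contradicting ETH. ∎

## 4. What remains open

Under ETH, the optimal exponent for $k$-means is $\Theta(kd)$ for all $k\ge2$ and $d\ge3$. In the plane with polynomially bounded coordinates, the exponent $\sqrt k$ is tight. For general planar inputs I have not determined the exponent. It lies between the $k^{\log_32}$ of Theorem 2 and the $k/(\log k)^{2/3}$ of [2].

## References

1. D. Aloise, A. Deshpande, P. Hansen, P. Popat. NP-hardness of Euclidean sum-of-squares clustering. *Machine Learning* 75, 2009.
2. Bai, Fomin, Xu. Exact Euclidean $k$-means: Faster in the plane, hard beyond it. 2026. Cited from [15].
3. R. Chitnis, N. Saurabh. Tight lower bounds for approximate & exact $k$-center in $\mathbb R^d$. SoCG 2022. arXiv:2203.08328.
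4. V. Cohen-Addad, A. de Mesmay, E. Rotenberg, A. Roytman. The bane of low-dimensionality clustering. SODA 2018. arXiv:1711.01171.
5. V. Cohen-Addad, Karthik C. S., D. Saulpic, C. Schwiegelshohn. Near-optimal bounds for parameterized Euclidean $k$-means. SoCG 2026. arXiv:2603.28268.
6. M. Cygan et al. *Parameterized Algorithms*. Springer, 2015.
7. A. Das et al. Parameterized complexity of $L_p$-Lipschitz constants for input convex neural networks and $L_p$-norm maximization over zonotopes. arXiv:2608.24865.
8. F. Fomin, P. Golovach, K. Simonov. Parameterized $k$-clustering: Tractability island. FSTTCS 2019.
9. R. Impagliazzo, R. Paturi, F. Zane. Which problems have strongly exponential complexity? *JCSS* 63, 2001.
10. M. Inaba, N. Katoh, H. Imai. Applications of weighted Voronoi diagrams and randomization to variance-based $k$-clustering. SoCG 1994.
11. A. Karatsuba, Yu. Ofman. Multiplication of multidigit numbers on automata. *Dokl. Akad. Nauk SSSR* 145, 1962.
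12. Karthik C. S., D. Minzer. Almost optimal lower bounds under Almost ETH for approximating Euclidean $k$-means. arXiv:2611.14892.
13. P. Koebe. Kontaktprobleme der konformen Abbildung. *Ber. Sächs. Akad. Wiss. Leipzig* 88, 1936.
14. M. Mahajan, P. Nimbhorkar, K. Varadarajan. The planar $k$-means problem is NP-hard. *TCS* 442, 2012.
15. J. Tan. Subexponential algorithms for continuous Euclidean $k$-means in subpolylogarithmic dimension. arXiv:2611.25305.
16. C. Tovey. A simplified NP-complete satisfiability problem. *Discrete Appl. Math.* 8, 1984.
17. R. Williams. On the difference between closest, furthest, and orthogonal pairs. SODA 2018.
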